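\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Mp}{\mathcal M^{+}}
\newcommand{\Mm}{\mathcal M^{-}}
\newcommand{\Cy}{\mathcal C}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sym}{Sym}

\title[The critical surface for parabolic equations]{The critical surface for fully nonlinear parabolic equations with mixed-norm sources}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
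We study the exponents for which solutions of $(\lambda,\Lambda)$-parabolic equations
\begin{equation}\label{Eq}\tag{Eq}
u_t-F(D^2u)=f(X,t)\quad\text{in }Q_1\subset\R^{n+1}
\end{equation}
are controlled by the mixed norm $\|f\|_{L^{p,q}}$. Set $k=(\sqrt\Lambda-\sqrt\lambda)/(\sqrt\Lambda+\sqrt\lambda)$ and $N=nq/(q-1)$. We prove that the critical exponent in the Aleksandrov--Krylov maximum principle is
\[
p_c(q)=\max\{\tfrac12,k^2\}\,N+O(N^{1/3}),
\]
with an absolute constant in the error term, whose power cannot be lowered. The same exponent is the threshold for the optimal H\"older estimate and, for convex $F$ in the range $q\le p$, $p>N/2$, for maximal $L^{p,q}$ regularity. In every dimension, the scaling condition $\frac np+\frac2q<2$ is sufficient for all $q$ near $1$ if and only if $\Lambda/\lambda<17+12\sqrt2$.
\end{abstract}

\maketitle

\section{Introduction}

In the regularity theory of non-divergence form equations, the source term is controlled through a quantitative maximum principle. For the heat equation $u_t-\Delta u=f$, with $f\in L^{p,q}=L^q_tL^p_X$, such a principle holds exactly when
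\[
\kappa=\kappa(n,p,q):=\frac np+\frac2q<2 .
\]
For measurable coefficients, and hence for fully nonlinear equations, more is needed. Krylov \cite{Kr76} and Tso \cite{Tso} treated $p=q=n+1$, and Nazarov \cite{Na} the exponents $p\ge q$ with $\frac np+\frac1q\le1$. The method of Fabes and Stroock \cite{FS} lowers $n+1$ to a non-explicit number $n_P$ that depends on the ellipticity, see \cite{Es,CKS}. Working with $\min\{p,q\}>n_P$, da Silva and Teixeira \cite{dST} found the optimal modulus of continuity of solutions in terms of $\kappa$. In particular, solutions are H\"older continuous with exponent $2-\kappa$ if $1<\kappa<\frac{n+2}{n_P}$. This leaves open where the H\"older regime actually ends.

The elliptic counterpart of this question, Pucci's conjecture, was recently settled by Chen, Trudinger and Wang \cite{CTW} and by Hung and Wu \cite{HW}. The paper \cite{CTW} also gives the sharp elliptic exponent for the class $\lambda I\le a\le\Lambda I$. On the parabolic side, Dong and Li \cite{DL} considered $n=1$ and $p=q$, and found the order of $2-n_P$ as the ellipticity degenerates.

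In this paper we locate the parabolic threshold, up to a lower order term, for all dimensions, mixed norms and ellipticity constants. The answer involves two quantities,
\[
k:=\frac{\sqrt\Lambda-\sqrt\lambda}{\sqrt\Lambda+\sqrt\lambda}
\qquad\text{and}\qquad N:=nq',\quad q'=\frac q{q-1}.
\]
The condition $\kappa<2$ reads $p>N/2$, and Nazarov's condition reads $p\ge N$. Let $p_c(q)$ be the infimum of the exponents $p$ for which the maximum principle holds in $L^{p,q}$. Our main result (Theorems \ref{thm:suff} and \ref{thm:nec}) gives
\begin{equation}\label{main}
\max\{\tfrac12,k^2\}\,N-1\ \le\ p_c(q)\ \le\ \max\{\tfrac12,k^2\}\,N+22\,N^{1/3}.
\end{equation}
Thus, to leading order, the critical surface is
\[
\max\{\tfrac12,k^2\}\,\frac np+\frac1q=1 .
\]
This is its exact tangent at $(\frac1p,\frac1q)=(0,1)$ in each fixed dimension, and its exact limit as $n\to\infty$. When $k^2>\frac12$ it is not a level set of $\kappa$. The transition $k^2=\frac12$ occurs at the ratio $\Lambda/\lambda=17+12\sqrt2\approx33.97$, whatever the dimension. The table summarizes the situation.

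\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|}
\hline
Coefficients & Critical exponent\\ \hline
constant & $p_c=N/2$\\ \hline
measurable, $\Lambda/\lambda<17+12\sqrt2$, $N$ large & $p_c=N/2$\\ \hline
measurable, $\Lambda/\lambda\ge17+12\sqrt2$, $N\ge3$ & $1-k^2\le p_c-k^2N\le22N^{1/3}$\\ \hline
\end{tabular}
\end{table}

We then show that $p_c$ governs the regularity of solutions to \eqref{Eq}. If $p>p_c(q)$ and $\kappa>1$, the H\"older estimate of \cite{dST} holds with exponent $2-\kappa$. If $p<p_c(q)$, Pucci's equation has no interior continuity estimate at all (Theorem \ref{thm:holder}). Finally, for convex $F$ we estimate $u_t$ and $D^2u$ in $L^{p,q}$ whenever $p>p_c(\min\{p,q\})$, and we show that this estimate fails for $N/2<p<p_c(q)$ (Theorem \ref{thm:sobolev}). Dong and Krylov \cite{DKr} proved such estimates for $p,q>n+1$.

The proof of \eqref{main} starts from the fact that a product of solutions of adjoint equations, in separate space variables and a common time variable, solves an adjoint equation with the same ellipticity. This trades dimension for integrability in time and leaves $N$ unchanged. For the upper bound we raise the dimension until the norm is unmixed, and use a parabolic version of the Hessian cone method of Kuo and Trudinger \cite{KT}. For the lower bound we descend to dimension one, and build a laminate whose oscillations in time are synchronized across space. Both arguments produce the constant $k^2$.

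We do not determine $p_c(q)$ exactly outside the first two rows of the table, and our upper bound improves on Nazarov's only when $(1-k^2)N^{2/3}>22$. The power $N^{1/3}$ in \eqref{main} is, however, optimal (Remark \ref{rem:third}).

\section{Definitions and preliminary results}

Throughout, $0<\lambda\le\Lambda$, $1<p<\infty$ and $1<q\le\infty$. Primes denote conjugate exponents, and $\|f\|_{p,q}=\big\|\|f(\cdot,t)\|_{L^p}\big\|_{L^q}$. We write $\T^n=\R^n/\mathbb Z^n$ and
\[
Q_r(X,t)=B_r(X)\times(t-r^2,t],\qquad \Cy_r(X,t)=B_r(X)\times(t-r^2,t+r^2).
\]
The parabolic boundary is denoted by $\partial_p$, and $C^{2,1}$ is the class of functions with continuous $u_t$ and $D^2u$. A \emph{coefficient matrix} is a smooth symmetric matrix field $a$ with $\lambda I\le a\le\Lambda I$. Pucci's operators are
\[
\Mp(Z)=\sup_{\lambda I\le a\le\Lambda I}a:Z,\qquad \Mm(Z)=\inf_{\lambda I\le a\le\Lambda I}a:Z .
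\]
The operator in \eqref{Eq} satisfies $F(0)=0$ and $\Mm(Z-Y)\le F(Z)-F(Y)\le\Mp(Z-Y)$. Unless stated otherwise, constants $C,c>0$ depend only on the dimension, the exponents, $\lambda$ and $\Lambda$.

We use the following classical facts about viscosity solutions, see \cite{Kr82,W,IS}, and also \cite{Da} for the last one.
\begin{enumerate}
\item[(R1)] Equation \eqref{Eq} obeys the comparison principle. The Cauchy--Dirichlet problem in a cylinder and the periodic Cauchy problem are solvable for continuous data.
\item[(R2)] If $f=0$, then $\osc_{Q_{\rho r}}u\le C\rho\osc_{Q_r}u$ for $0<\rho<1$.
\item[(R3)] If $F$ is convex or concave and $f$ is smooth, solutions are $C^{2,1}$ in the interior. If moreover $f=0$, then $\osc_{\Cy_{\rho r}}D^2u\le C\rho^\gamma r^{-2}\sup_{\Cy_r}|u|$ for $\rho\le\frac12$, with a universal $\gamma>0$.
\item[(R4)] If $v\ge0$ and $v_t-\Mp(D^2v)\le0$ in $Q_r(z)$, then $v(z)\le C\fint_{Q_r(z)}v$.
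\item[(R5)] If $v\in C^{2,1}(\Cy_r)$ and $v_t-\Mm(D^2v)\ge0$, then $\fint_{\Cy_{r/2}}|D^2v|^\varepsilon\le C(r^{-2}\sup_{\Cy_r}|v|)^\varepsilon$, with a universal $\varepsilon\in(0,1)$.
\end{enumerate}

\begin{definition}
The pair $(p,q)$ is \emph{admissible} in dimension $n$ if there is $C$ such that
\[
\sup_{Q_1}u\le\sup_{\partial_pQ_1}u+C\|f\|_{L^{p,q}(Q_1)}
\]
whenever $u,f\in C(\overline{Q_1})$ and $u_t-\Mp(D^2u)\le f$ in the viscosity sense. We set $p_c(q)=\inf\{p>1:(p,q)\text{ is admissible}\}$.
\end{definition}

By H\"older's inequality, $(p,q)$ is admissible for every $p>p_c(q)$.

An \emph{adjoint density} is a smooth positive function $g$ on $\T^n\times[0,1]$ with $\int g\,dX=1$ that solves $g_t+\partial_{ij}(a_{ij}g)=0$ for some coefficient matrix $a$. If $v\in C^{2,1}$ is periodic, or compactly supported in $X\in\R^n$, then
\begin{equation}\label{dual}
\frac d{dt}\int vg\,dX=\int(v_t-a:D^2v)\,g\,dX .
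\end{equation}

\begin{proposition}\label{prop:equiv}
The following are equivalent.
\begin{enumerate}
\item[(a)] The pair $(p,q)$ is admissible.
\item[(b)] For every coefficient matrix $a$ and every smooth $f\ge0$ on $\overline{Q_1}$ vanishing near $\partial_pQ_1$, the solution of $u_t-a:D^2u=f$ with $u=0$ on $\partial_pQ_1$ satisfies $u\le C\|f\|_{p,q}$.
\item[(c)] Adjoint densities are uniformly bounded in $L^{p',q'}(\T^n\times(0,1))$.
\item[(d)] For every $f\in C(\overline{Q_r})$ there is $W\in C^{2,1}(\overline{Q_r})$ such that
\[
W_t-\Mp(D^2W)\ge|f|,\qquad 0\le W\le Cr^{2-\kappa}\|f\|_{L^{p,q}(Q_r)} .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Clearly (a) implies (b), and (d) implies (a) by comparison.

Assume (b). Let $g$ be an adjoint density with matrix $a$, both regarded as periodic functions on $\R^n$. Let $f\ge0$ be smooth, nonzero and compactly supported in $(0,1)^{n+1}$. Put $R=2\sqrt n$ and solve $u_t-a:D^2u=f$ in $B_R\times(0,1]$ with zero data. Since $u$ vanishes for small $t$, we may extend it by zero to earlier times and apply (b) after scaling. Thus $S:=\sup u\le C\|f\|_{p,q}$.

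Take $\chi$ smooth, concave and nondecreasing, with $\chi'=1$ on $(-\infty,2S]$ and $\chi=0$ on $[3S,\infty)$. Set $v=\chi(u+4S|X|^2/R^2)$. Then $|v|\le3S$, and $v$ vanishes near $\partial B_R$. The argument of $\chi$ is at most $2S$ on the support of $f$, so concavity gives $v_t-a:D^2v\ge f-CS$. By \eqref{dual}, $\iint fg\le CS\le C\|f\|_{p,q}$. This is (c).

Assume (c). By scaling, it suffices to prove (d) in the cylinder $Q_{1/4}(0,1)\subset\T^n\times(0,1]$, for $f\ne0$. Choose a smooth $\tilde f\ge0$ on $\T^n\times\R$ that vanishes for $t\le\frac12$, dominates $|f|$ on the cylinder, and has $\|\tilde f\|_{p,q}\le2\|f\|_{p,q}$. Let $W\ge0$ solve $W_t-\Mp(D^2W)=\tilde f$, with $W=0$ for $t\le\frac12$. It is $C^{2,1}$ by (R3).

Given $\delta>0$, a partition of unity provides a coefficient matrix with $a:D^2W\ge\Mp(D^2W)-\delta$ for $|t|\le1$. For $t_0\in(0,1]$, solve the adjoint equation on $[t_0-1,t_0]$, prescribing any smooth positive probability density $g(\cdot,t_0)$. By \eqref{dual} and (c),
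\[
\int W(X,t_0)g(X,t_0)\,dX\le\iint(\tilde f+\delta)g\le C\|f\|_{p,q}+\delta .
\]
As $g(\cdot,t_0)$ and $\delta$ are arbitrary, (d) follows.
\end{proof}

The first part of the next lemma is an instance of the tensor power trick.

\begin{lemma}\label{lem:tensor}
\begin{enumerate}
\item[(i)] Let $M\ge1$ be an integer. If $(p,q_1)$ is admissible in dimension $nM$ and $q'=Mq_1'$, then $(p,q)$ is admissible in dimension $n$.
\item[(ii)] If $(p_1,q_1)$ is admissible, $p\ge p_1$ and $p/q'\ge p_1/q_1'$, then $(p,q)$ is admissible in the same dimension.
\end{enumerate}
\end{lemma}

\begin{proof}
We use (c). Let $g$ be an adjoint density on $\T^n$ with matrix $a$. Then $G=\prod_{i=1}^Mg(X^i,t)$ is an adjoint density on $\T^{nM}$ with matrix $\diag(a(X^1,t),\dots,a(X^M,t))$, and
\[
\|G(\cdot,t)\|_{p'}^{q_1'}=\|g(\cdot,t)\|_{p'}^{Mq_1'} .
\]
This proves (i). For (ii), since $\|g(\cdot,t)\|_1=1$, H\"older's inequality gives $1\le\|g(\cdot,t)\|_{p'}\le\|g(\cdot,t)\|_{p_1'}^{p_1/p}$. It remains to note that $q'p_1/p\le q_1'$.
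\end{proof}

\section{The maximum principle above the critical surface}

For $Z\in\Sym(m)$, let $\sigma_i(Z)$ be the $i$th elementary symmetric function of its eigenvalues, and let $\Gamma_l=\{\sigma_1>0,\dots,\sigma_l>0\}$. We use the same notation for vectors. The following facts are standard, see \cite{CNS,KT}.

The set $\Gamma_l$ is an open convex cone, preserved by adding nonnegative matrices. On it, $\Phi=\sigma_l^{1/l}$ is concave, $D\Phi>0$ and $\Phi\le C\sigma_1$. For $l\ge2$,
\begin{equation}\label{block}
\diag(H,\tau)\in\Gamma_l\iff H\in\Gamma_{l-1}\ \text{ and }\ \sigma_l(H)+\tau\sigma_{l-1}(H)>0 .
\end{equation}
Finally, the matrix field $D\sigma_i(D^2v)$ is divergence free for smooth $v$.

For $m\ge2$ we set
\[
l(m)=\min\big\{m,\ \lceil k^2m+9m^{1/3}\rceil\big\}\ge2 .
\]
We first show that $\Gamma_{l(m)}$ lies inside the cone where Pucci's minimal operator is positive. The recurrence in the proof is that of the Krawtchouk polynomials, which also govern the elliptic problem in \cite{CTW}.

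\begin{lemma}\label{lem:cone}
Let $l=l(m)$. There is $c>0$ such that $\Mm(Z)\ge c\,\sigma_l(Z)^{1/l}$ for all $Z\in\Gamma_l\subset\Sym(m)$.
\end{lemma}

\begin{proof}
If $l=m$, then $Z>0$ and the claim is clear. Let $l<m$. Define $\beta\in(k,1)$ and $K>\Lambda/\lambda$ by
\[
\beta^2=k^2+0.8\,m^{-2/3},\qquad K=\Big(\frac{1+\beta}{1-\beta}\Big)^2 .
\]
It suffices to prove that $\sum\mu_i^+\ge K\sum\mu_i^-$ for every vector $\mu\in\Gamma_l$. Indeed, this gives $\Mm(Z)\ge(\lambda-\Lambda/K)\,\sigma_1(Z)$.

Suppose that $\mu$ has $j\ge1$ negative entries. Averaging the negative entries, and separately the remaining ones, keeps $\mu$ in $\Gamma_l$ and preserves both sums. So we may assume that $m-j$ entries equal $1$ and $j$ entries equal $-\rho<0$. The desired inequality $m-j\ge K\rho j$ becomes
\begin{equation}\label{goal}
\frac jm(1+\rho)\le U^2,\qquad U:=\Big(\frac{1+\rho}{1+K\rho}\Big)^{1/2}.
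\end{equation}
Increasing entries, we see that $(1,\dots,1,-\rho)\in\Gamma_l$, whence $\rho<(m-l)/l$. Therefore
\[
d(\xi):=\sqrt{1-\xi}-\sqrt{\rho\xi}
\]
is positive and decreasing on $[0,l/m]$.

\emph{Step 1: an upper bound for $j$.} The polynomial $P(x)=(1+x)^{m-j}(1-\rho x)^j=\sum\sigma_ix^i$ satisfies $(1+x)(1-\rho x)P'=(S-m\rho x)P$, where $S=m-j(1+\rho)$. That is,
\begin{equation}\label{rec}
S\sigma_i=(i+1)\sigma_{i+1}+(1-\rho)i\,\sigma_i+\rho(m-i+1)\sigma_{i-1}.
\end{equation}
Let $w=\lfloor5m^{1/3}\rfloor$. Let $(v_i)$ be the first Dirichlet eigenvector of the discrete Laplacian on $\{l-w,\dots,l-1\}$, extended by zero and normalized by $\sum v_i^2=1$. Then
\[
\sum(v_{i+1}-v_i)^2\le\frac{\pi^2}{(w+1)^2}\le0.4\,m^{-2/3}.
\]
Recall that $\sigma_0,\dots,\sigma_l>0$. Multiply \eqref{rec} by $v_i^2/\sigma_i$, sum, and apply the arithmetic--geometric mean inequality to adjacent terms. With $b_i=\sqrt{(i+1)(m-i)}$ we obtain
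\begin{align*}
S&\ge\sum(1-\rho)i\,v_i^2+2\sqrt\rho\sum b_iv_iv_{i+1}\\
&=\sum\big[(1-\rho)i+\sqrt\rho\,(b_i+b_{i-1})\big]v_i^2-\sqrt\rho\sum b_i(v_{i+1}-v_i)^2 .
\end{align*}
Now $b_i\le m$ and $b_i+b_{i-1}\ge2\sqrt{i(m-i)}$, so the bracket is at least $m-m\,d(i/m)^2$. Hence
\begin{equation}\label{step1}
\frac jm(1+\rho)\le d(\xi)^2+0.4\sqrt\rho\,m^{-2/3},\qquad \xi:=\frac{l-w}m\ge\beta^2+3.2\,m^{-2/3}.
\end{equation}

\emph{Step 2: $d(\beta^2)\le U$.} Write $\beta=\sin\psi$ and $\sqrt\rho=\tan\phi$ with acute angles. Then $d(\beta^2)=\cos(\psi+\phi)/\cos\phi>0$, and the claim is equivalent to $\tan(\psi+\phi)\ge\sqrt K\tan\phi$. This holds because
\[
\frac{\tan(\psi+\phi)}{\tan\phi}=\frac{\sin(\psi+2\phi)+\beta}{\sin(\psi+2\phi)-\beta}\ge\frac{1+\beta}{1-\beta}.
\]

\emph{Step 3: absorbing the error.} By Step 2,
\[
U^2-d(\xi)^2\ge U\big(d(\beta^2)-d(\xi)\big)\ge\frac{\xi-\beta^2}2\,U\Big(\frac1{\sqrt{1-\beta^2}}+\sqrt\rho\Big).
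\]
We have $U\ge K^{-1/2}=\frac{1-\beta}{1+\beta}$. Also $\beta\sqrt\rho<\sqrt{1-\beta^2}$, since $d(\beta^2)>0$. Consequently
\[
U\Big(\frac1{\sqrt{1-\beta^2}}+\sqrt\rho\Big)\ge\sqrt\rho\,\frac{1+\beta-\beta^2}{(1+\beta)^2}\ge\frac{\sqrt\rho}4 .
\]
Thus $U^2-d(\xi)^2\ge0.4\sqrt\rho\,m^{-2/3}$, and \eqref{step1} gives \eqref{goal}.
\end{proof}

Next we use a parabolic Hessian equation to produce supersolutions that are small on average.

\begin{lemma}\label{lem:barrier}
Let $l=l(n+1)$. For every smooth $f\ge0$ on $\T^n\times[0,1]$ there is a smooth $W\ge0$ such that
\[
W_t-\Mp(D^2W)\ge f,\qquad\sup_{0\le t\le1}\int_{\T^n}W(X,t)\,dX\le C\|f\|_{L^l}.
\]
\end{lemma}

\begin{proof}
By homogeneity we may assume $\|f\|_{L^l}=1$. Put $\varphi=1+f$ and consider
\begin{equation}\label{hess}
\Phi(Z)=\varphi,\quad Z=\diag(H,w_t/\lambda)\in\Gamma_l,\quad H=I-D^2w,\qquad w(\cdot,0)=0 .
\end{equation}
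By \eqref{block}, this is the equation
\begin{equation}\label{hess2}
w_t=\lambda\,\frac{\varphi^l-\sigma_l(H)}{\sigma_{l-1}(H)},\qquad H\in\Gamma_{l-1}.
\end{equation}
It is parabolic because $D\Phi>0$, and its right-hand side is convex in $D^2w$ because $\Phi$ is concave.

\emph{Existence.} In this paragraph only, constants may depend on $f$. A smooth solution exists for a short time, and we bound it on its interval of existence. We have $H\ge I$ at a spatial maximum of $w$ and $H\le I$ at a spatial minimum, so $|w|\le C$. Consider the linearized operator
\[
\mathcal Lv=D\Phi(Z):\diag(-D^2v,v_t/\lambda).
\]
Differentiating \eqref{hess} gives $\mathcal Lw_t=\varphi_t$ and, by concavity, $\mathcal Lw_{ee}\ge\varphi_{ee}$ for unit vectors $e\in\R^n$. By concavity and homogeneity,
\[
\mathcal L(A\lambda t-w)=D\Phi(Z):\diag(I,A)-\varphi\ge\Phi(\diag(I,A))-\varphi\ge1
\]
for a large constant $A$. The maximum principle now gives $|w_t|\le C$ and $w_{ee}\ge-C$. Since $\sigma_1(H)>0$ and $\Phi(Z)\ge1$, the matrix $Z$ stays in a compact subset of $\Gamma_l$. Thus \eqref{hess2} is uniformly parabolic along the solution. The Evans--Krylov theorem \cite{Kr82} and Schauder estimates extend $w$ smoothly up to $t=1$.

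\emph{The supersolution.} By Lemma \ref{lem:cone},
\[
c\varphi\le\Mm(Z)\le w_t+\Mm(I-D^2w)\le w_t+n\Lambda-\Mp(D^2w).
\]
Hence $W=(w+n\Lambda t)/c$ satisfies the required differential inequality, and $W\ge0$ by the maximum principle.

\emph{The integral bound.} Let $H_s=I-sD^2w$ for $0\le s\le1$. By convexity $H_s\in\Gamma_{l-1}$. Since $D\sigma_i(H_s)$ is divergence free, $\int\sigma_i(H_s)\,dX=\binom ni$. Consider the usual Hessian energy
\[
J(t)=\int_0^1\!\!\int_{\T^n}w\,\sigma_{l-1}(H_s)\,dX\,ds .
\]
Integrating by parts twice and using \eqref{hess2},
\[
J'=\int_0^1\!\!\int w_t\,\partial_s\big(s\,\sigma_{l-1}(H_s)\big)\,dX\,ds=\int w_t\,\sigma_{l-1}(H)\,dX=\lambda\int\varphi^l\,dX-\lambda\binom nl .
\]
Therefore $\binom n{l-1}\min w(\cdot,t)\le J(t)\le2^l\lambda$.

Let $X_0$ be a minimum point of $w(\cdot,t)$. As $\sigma_1(H)>0$, the function $w-\frac12|X-X_0|^2$ is superharmonic. So the nonnegative function $w-w(X_0,t)$ has mean at most $n/2$ over $B_{\sqrt n}(X_0)$. This ball contains a period cell, and we conclude that $\int_{\T^n}w\,dX\le C$.
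\end{proof}

\begin{lemma}\label{lem:unmixed}
If $p,q\ge l(n+1)$ and $\kappa<2$, then $(p,q)$ is admissible in dimension $n$.
\end{lemma}

\begin{proof}
We verify (b) in Proposition \ref{prop:equiv}. Let $a,f,u$ be as there, extend $f$ by zero, and put $l=l(n+1)$. Fix $z_0=(X_0,t_0)\in Q_1$ and consider only times $t\le t_0$.

Let $r_j=2^{1-j}$ for $j\ge0$. Choose smooth cutoffs $0\le\eta_j\le1$, equal to $1$ in $Q_{r_j}(z_0)$ and to $0$ outside $Q_{2r_j}(z_0)$. Then $\eta_0f=f$. Let $u_j\ge0$ solve the same problem as $u$ with source $f_j=(\eta_j-\eta_{j+1})f$, and extend $u_j$ by zero outside $Q_1$. It vanishes for $t\le t_0-4r_j^2$.

Extend $f_j$ periodically in space with period $8r_j$, and apply Lemma \ref{lem:barrier}, rescaled, on the time interval $[t_0-64r_j^2,t_0]$. The resulting supersolution dominates $u_j$ by comparison. On the other hand, $f_j=0$ in $Q_{r_j/2}(z_0)$, so $u_j$ is a viscosity subsolution of the homogeneous Pucci equation there. By (R4) and H\"older's inequality,
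\[
u_j(z_0)\le C\fint_{Q_{r_j/2}(z_0)}u_j\le Cr_j^2\Big(\fint_{Q_{2r_j}(z_0)}f^l\Big)^{1/l}\le Cr_j^{2-\kappa}\|f\|_{p,q}.
\]
The solution with source $\eta_jf$ is at most $4r_j^2\sup f$, which tends to zero. Hence $u(z_0)=\sum_ju_j(z_0)\le C\|f\|_{p,q}$.
\end{proof}

\begin{theorem}\label{thm:suff}
Let $N=nq'$. If $p>N/2$ and $p\ge k^2N+22N^{1/3}$, then $(p,q)$ is admissible.
\end{theorem}

\begin{proof}
For every integer $d\ge1$ we have
\begin{equation}\label{lbound}
l(d+1)\le1+k^2d+13\,d^{1/3}.
\end{equation}
If $q\ge p$, then $N\ge n$ gives $q\ge p\ge l(n+1)$, and Lemma \ref{lem:unmixed} applies.

Suppose $q<p$, and set
\[
M=\lfloor q'/p'\rfloor\ge1,\qquad d=nM,\qquad p_1=1+\frac{Mp}{q'}=1+\frac{dp}N .
\]
Then $p_1\le1+p/p'=p$, and $p_1>(d+2)/2$ because $p>N/2$. Since $p\ge22$, we have $d/N=M/q'\ge1/(2p')\ge1/2.1$. So by \eqref{lbound},
\[
p_1\ge1+k^2d+22\,(d/N)^{2/3}d^{1/3}\ge l(d+1).
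\]
By Lemma \ref{lem:unmixed}, $(p_1,p_1)$ is admissible in dimension $d$. By Lemma \ref{lem:tensor}(i), $(p_1,q_1)$ is admissible in dimension $n$, where $q_1'=Mp_1'$. Finally $p_1/q_1'=(p_1-1)/M=p/q'$, and Lemma \ref{lem:tensor}(ii) concludes the proof.
\end{proof}

\section{Failure below the critical surface}

We now construct adjoint densities with large mixed norms. The two elementary oscillations that we use, one in space and one in time, are those of Dong and Li \cite{DL}, who adapted the staircase laminates of \cite{AFS}. In a staircase, a region that leaves the growing branch is not modified again. Here each point moves back and forth between two states, and all points oscillate in time simultaneously.

\begin{lemma}\label{lem:laminate}
Let $n=1$, $k(s-1)>1$ and $1<p<1+k^2(s-1)$. Then adjoint densities are not uniformly bounded in $L^{p',s}$.
\end{lemma}

\begin{proof}
We construct smooth pairs $(g,B)$ on $\T\times[0,1]$ such that
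\begin{equation}\label{pair}
g_t+B_{xx}=0,\qquad\int g\,dx=1,\qquad(g,B)\in\Sigma:=\{\lambda g<B<\Lambda g\}.
\end{equation}
Then $g$ is an adjoint density with $a=B/g$. The set $\Sigma$ is open and convex. The first two conditions are preserved when we add $(\phi_{xx},-\phi_t)$, for any smooth $\phi$.

\emph{Step 1: two operations.} Consider a number $\theta\in(0,1]$ and a finite list of points $z_i=(g_i,B_i)\in\Sigma$ with weights $\nu_i>0$. Call these data \emph{realizable} if for every $\eta>0$ there are a solution of \eqref{pair} and finitely many disjoint open time intervals $I$, of total length at least $(1-\eta)\theta$, with the following property. For each $I$ there are disjoint sets $E_{I,i}\subset\T$, each a finite union of open intervals, such that
\[
|E_{I,i}|\ge(1-\eta)\nu_i\qquad\text{and}\qquad(g,B)=z_i\ \text{ on }E_{I,i}\times I .
\]
We claim that the following operations preserve realizability.
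\begin{enumerate}
\item[(T)] Let $h>0$, and suppose that $(1+h)B_i=B_i^*+hB_i^{**}$ for every $i$, with $(g_i,B_i^*)$ and $(g_i,B_i^{**})$ in $\Sigma$. Replace each $z_i$ by $(g_i,B_i^*)$, and $\theta$ by $\theta/(1+h)$.
\item[(S)] Suppose that $g_i=\omega_ig_i^*+(1-\omega_i)g_i^{**}$, with $0<\omega_i<1$ and with $(g_i^*,B_i)$ and $(g_i^{**},B_i)$ in $\Sigma$. Replace each $z_i$ by these two points, with weights $\omega_i\nu_i$ and $(1-\omega_i)\nu_i$.
\end{enumerate}
To see this, choose cutoffs $\zeta_I\in C_c^\infty(I)$ and $\chi_{I,i}\in C_c^\infty(E_{I,i})$ with values in $[0,1]$, equal to $1$ on subintervals of almost full measure.

For (T), let $\psi$ be $1$-periodic, with $\psi'$ a slight mollification of the mean zero step function equal to $1$ on an interval of length $1/(1+h)$ and to $-1/h$ on the rest of the period. Take
\[
\phi=-\delta\sum_{I,i}(B_i^*-B_i)\,\chi_{I,i}(x)\,\zeta_I(t)\,\psi(t/\delta).
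\]
On $E_{I,i}\times I$, the new pair lies within $O(\delta)$ of the segment joining $(g_i,B_i^*)$ and $(g_i,B_i^{**})$. So it lies in $\Sigma$ for small $\delta$. It equals $(g_i,B_i^*)$ on the open rectangles where $\chi_{I,i}=\zeta_I=1$ and $\psi'(t/\delta)=1$. Since $\psi$ does not depend on $i$, the new time intervals are the same for all $i$.

For (S), let $\psi_i$ be $1$-periodic, with $\psi_i''$ a slight mollification of the step function with values $g_i^*-g_i$ and $g_i^{**}-g_i$ on intervals of lengths $\omega_i$ and $1-\omega_i$. Take $\phi=\delta^2\sum\chi_{I,i}(x)\zeta_I(t)\psi_i(x/\delta)$ and argue in the same way. This proves the claim.

\emph{Step 2: two states.} Choose $\beta\in(0,k)$ so close to $k$ that
\begin{equation}\label{beta}
\mu:=\beta(s-1)>1\qquad\text{and}\qquad p-1<\beta\mu .
\end{equation}
Since $\beta<k$, there is $b>0$ such that $e_1=b(1-\beta)^2$ and $e_2=b(1+\beta)^2$ lie in $(\lambda,\Lambda)$. Set
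\[
a_1=bs'(1-\beta),\qquad a_2=bs'(1+\beta).
\]
As $1<s'<1+\beta$, we have $e_1<a_1<a_2<e_2$. A point $(g,B)$ has \emph{type} $j\in\{1,2\}$ if $B=a_jg$. We start from $\theta=1$ and the single point $(1,a_1)$ with weight $1$. Fix a small $h>0$, and repeat the following cycle.

First apply (T), with $B^{**}=e_jg$ at points of type $j$. Then $B^*=(1+hc_j)B$, where
\[
c_1=1-\frac{e_1}{a_1}=\frac{1+\mu}s>0,\qquad c_2=1-\frac{e_2}{a_2}=\frac{1-\mu}s<0 .
\]
For small $h$, the new ratio $B^*/g$ lies in $(a_1,a_2)$. So we can apply (S) to split $(g,B^*)$ into the points $(B^*/a_1,B^*)$ and $(B^*/a_2,B^*)$. The fraction of the weight that changes type is
\[
\frac{\big|a_j^{-1}-a_j^{-1}(1+hc_j)^{-1}\big|}{a_1^{-1}-a_2^{-1}}=\frac hsP_j+O(h^2),
\]
where
\[
P_1=\frac{(\mu+1)(1+\beta)}{2\beta},\qquad P_2=\frac{(\mu-1)(1-\beta)}{2\beta}.
\]

\emph{Step 3: growth.} Let $r=p'$, and let $Y_j$ be the sum of $\nu_iB_i^r$ over the points of type $j$. Each cycle multiplies the vector $(Y_1,Y_2)$ by the same matrix with positive entries,
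\[
T_h=I+\frac hs(rI+E)+O(h^2),\qquad E=\begin{pmatrix}r\mu-P_1&P_2\\P_1&-r\mu-P_2\end{pmatrix}.
\]
Since $P_1-P_2=\mu+1/\beta$, we obtain from \eqref{beta} that
\[
\det E=-r\mu\Big(\frac\mu{p-1}-\frac1\beta\Big)<0 .
\]
So the larger eigenvalue $\epsilon$ of $E$ is positive and simple. The Perron root $\varrho_h$ of $T_h$ therefore satisfies
\[
\varrho_h^{s/r}=1+h(1+\epsilon/r)+O(h^2)>1+h
\]
if $h$ is small. After $L$ cycles we have $\theta=(1+h)^{-L}$ and $Y_1+Y_2\ge c\varrho_h^L$, with $c$ independent of $L$. Realizing these data with $\eta=\frac12$ gives an adjoint density with
\[
\int_0^1\Big(\int_\T g^r\,dx\Big)^{s/r}dt\ge c\,\bigg(\frac{\varrho_h^{s/r}}{1+h}\bigg)^L .
\]
The right-hand side tends to infinity with $L$.
\end{proof}

\begin{theorem}\label{thm:nec}
Let $(p,q)$ be admissible and $N=nq'$. Then $p>N/2$. If $k(N-1)>1$, then also
\[
p\ge1+k^2(N-1).
\]
\end{theorem}

\begin{proof}
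Let $g(\cdot,t)$ be the periodic heat kernel of $\lambda\Delta$ at time $1+\delta-t$. Then $\|g(\cdot,t)\|_{p'}^{q'}\ge c(1+\delta-t)^{-N/(2p)}$. Letting $\delta\to0$ in Proposition \ref{prop:equiv}(c) shows that $p>N/2$.

By Lemma \ref{lem:tensor}(i) with $M=n$, adjoint densities in dimension one are uniformly bounded in $L^{p',N}$. The second assertion follows from Lemma \ref{lem:laminate} with $s=N$.
\end{proof}

\begin{corollary}
The bounds \eqref{main} hold for all $n$, $q$, $\lambda$ and $\Lambda$. Moreover:
\begin{enumerate}
\item[(i)] If $\Lambda/\lambda<17+12\sqrt2$ and $N^{2/3}\ge22/(\frac12-k^2)$, then $(p,q)$ is admissible if and only if $\kappa<2$.
\item[(ii)] If $\Lambda/\lambda\ge17+12\sqrt2$ and $N\ge3$, then $p_c(q)\ge1+k^2(N-1)\ge(N+1)/2$. In particular, $\kappa<2$ is not sufficient.
\end{enumerate}
\end{corollary}

\begin{proof}
Combine Theorems \ref{thm:suff} and \ref{thm:nec}, noting that $k^2=\frac12$ exactly when $\Lambda/\lambda=(3+2\sqrt2)^2$. In the case $k(N-1)\le1$, the lower bound in \eqref{main} holds because $k^2N\le2$ and $p_c\ge\max\{1,N/2\}$.
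\end{proof}

\begin{remark}\label{rem:third}
The power $\frac13$ in \eqref{main} is optimal: for fixed $\lambda<\Lambda$ there is $c>0$ such that
\[
p_c(\infty)\ge k^2n+cn^{1/3}\quad\text{for all large }n.
\]
In the proof, constants depend only on $K=\Lambda/\lambda$.

Suppose that $(p,\infty)$ is admissible. Let $u(X)$ be smooth, vanish on $\partial B_1$ and satisfy $-\Mp(D^2u)\le f(X)$. Apply the parabolic estimate to $u-(\sup u)(2-|X|^2)e^{-n\lambda(t+1)}$. If $2e^{-n\lambda}<1$, this bounds $\sup u$ by a multiple of $\|f\|_p$.

Fix $1\le m<n$, and put $\rho=(n-m)/(mK)$ and $b_j=\sqrt{(j+1)(n-j)}$. By the sharpness part of \cite[Theorem 1.2]{CTW}, the elliptic bound forces $(1+\rho)p$ to be at least the minimum of
\[
\sum_{j=0}^{m-1}\big[n-j+\rho j-\sqrt\rho\,(b_j+b_{j-1})\big]v_j^2+\sqrt\rho\sum_{j=0}^{m-1}b_j(v_{j+1}-v_j)^2
\]
over unit vectors $(v_0,\dots,v_m)$ with $v_m=0$. Take $m=\lfloor n/(1+\sqrt K)\rfloor$, so that $\rho=K^{-1/2}+O(1/n)$. The bracket is at least
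\[
\big(\sqrt{n+1-j}-\sqrt{\rho(j+1)}\big)^2-1-\rho\ge(1+\rho)k^2n+c(m-j)-C .
\]
If half of $\sum v_j^2$ comes from indices with $m-j\ge n^{1/3}$, the term $c(m-j)$ contributes at least $cn^{1/3}$. Otherwise the second sum does, by the discrete Poincar\'e inequality on the remaining indices, where $b_j\ge cn$.
\end{remark}

\section{Optimal $C^{\alpha,\frac\alpha2}$ regularity}

We now show that the H\"older estimate of \cite{dST} holds precisely for admissible pairs. The exponent $2-\kappa$ cannot be improved even for the heat equation. We state the result as an a priori estimate. Its constant does not depend on the modulus of continuity of $f$.

\begin{theorem}\label{thm:holder}
\begin{enumerate}
\item[(i)] Let $(p,q)$ be admissible with $\kappa>1$, and put $\alpha=2-\kappa$. If $f\in C(Q_1)$ and $u$ is a viscosity solution of \eqref{Eq}, then
\[
\|u\|_{C^{\alpha,\frac\alpha2}(Q_{1/2})}\le C\big(\|u\|_{L^\infty(Q_1)}+\|f\|_{L^{p,q}(Q_1)}\big).
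\]
\item[(ii)] If $(p,q)$ is not admissible, there are $u_j\in C^{2,1}(\Cy_1)$ and $f_j\in C_c^\infty(\Cy_{1/j})$ such that $\partial_tu_j-\Mp(D^2u_j)=f_j$ in $\Cy_1$ and
\[
0\le u_j\le1,\qquad\|f_j\|_{p,q}\to0,\qquad\osc_{\Cy_{1/j}}u_j=1 .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
(i) By Theorem \ref{thm:nec}, $0<\alpha<1$. Fix $z\in Q_{1/2}$ and $r\le\frac14$, and put $\omega(r)=\osc_{Q_r(z)}u$. Let $W$ be given by Proposition \ref{prop:equiv}(d) in $Q_r(z)$. Let $h$ solve $h_t-F(D^2h)=0$ there, with $h=u$ on the parabolic boundary.

By ellipticity, $u-W$ is a subsolution and $u+W$ is a supersolution of the equation for $h$. Hence $|u-h|\le W$. The oscillation of $h$ is at most $\omega(r)$, so (R2) yields
\[
\omega(\rho r)\le C_0\rho\,\omega(r)+Cr^\alpha\|f\|_{p,q},\qquad0<\rho<1 .
\]
Fix $\rho$ with $C_0\rho\le\frac12\rho^\alpha$. Iteration gives $\omega(r)\le Cr^\alpha(\|u\|_\infty+\|f\|_{p,q})$ for all $r\le\frac14$, which is the claim.

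(ii) Statement (b) of Proposition \ref{prop:equiv} fails. By scaling, for each $j\ge2$ there is a solution $v$ of a linear problem as in (b), posed in $Q_{1/j}$, with $\sup v\ge1$ and with source $f\ge0$ of norm at most $1/j$. Extend $f$ to a nonnegative function in $C_c^\infty(\Cy_{1/j})$, at most doubling its norm.

Let $V\ge0$ solve $V_t-\Mp(D^2V)=f$ in $\Cy_1$ with zero data. Then $V\in C^{2,1}(\Cy_1)$ by (R3), and $V\ge v$ in $Q_{1/j}$ by comparison. Moreover, $V$ vanishes for $t\le-j^{-2}$ and attains its maximum on the support of $f$. Take $u_j=V/\sup V$ and $f_j=f/\sup V$.
\end{proof}

\section{$W^{2,1}_{p,q}$ estimates for convex equations}

In this last section we combine the barriers of Proposition \ref{prop:equiv} with the sharp function method of Dong and Krylov \cite{DKr}.

We need two facts about $L^{p,q}(\R^{n+1})$, for $1<p,q<\infty$. The Hardy--Littlewood operators $M_X$ and $M_t$, acting in space and in time, are bounded on it \cite{FeS}. Also, $\|\phi\|_{p,q}\le C\|\phi^\sharp\|_{p,q}$ for bounded $\phi$ of compact support, where $\phi^\sharp(z)$ is the supremum of the mean oscillations of $\phi$ over the cylinders $\Cy_r(z)$, see \cite{DKi}.

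\begin{theorem}\label{thm:sobolev}
Let $1<q<\infty$, and let $F$ be convex or concave. If $p>p_c(\min\{p,q\})$, then
\begin{equation}\label{CZ}
\|u_t\|_{p,q}+\|D^2u\|_{p,q}\le C\|u_t-F(D^2u)\|_{p,q}\qquad\text{for all }u\in C_c^{2,1}(\R^{n+1}).
\end{equation}
If $N/2<p<p_c(q)$, then \eqref{CZ} fails for $F=\Mp$.
\end{theorem}

\begin{proof}
Let $\bar q=\min\{p,q\}$. Choose $p_c(\bar q)<p_1<p_0<p$, and define $q_0$ by $q_0'=\bar q'p_0/p_1$. Then $q_0<\bar q$, and $(p_0,q_0)$ is admissible by Lemma \ref{lem:tensor}(ii). Since $p/p_0$, $p/q_0$ and $q/q_0$ all exceed $1$, the operator
\[
\mathfrak M\phi=\Big(M_t\big[(M_X|\phi|^{p_0})^{q_0/p_0}\big]\Big)^{1/q_0}
\]
is bounded on $L^{p,q}$. Its value at $z$ dominates the normalized $L^{p_0,q_0}$ norm of $\phi$ on every $\Cy_r(z)$.

Put $f=u_t-F(D^2u)$ and $G=|u_t|+|D^2u|$. Fix $z$ and $r$, and center all cylinders at $z$. By Theorem \ref{thm:nec}, $\kappa(n,p_0,q_0)<2$. Hence there is an affine function $L(X)$ such that
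\begin{equation}\label{embed}
\sup_{\Cy_r}|u-L|\le Cr^2\,\mathfrak MG(z).
\end{equation}
Indeed, the parabolic Poincar\'e inequality gives this bound for the mean of $|u-L|$ over $\Cy_{2r}$. The heat potential of $(u_t-\Delta u)\mathbf 1_{\Cy_{2r}}$ obeys the same bound pointwise, by H\"older's inequality. The difference of these two functions is caloric in $\Cy_{2r}$, so its supremum over $\Cy_r$ is controlled by its mean absolute value.

Apply Proposition \ref{prop:equiv}(d) in a cylinder $Q_{2r}$ that lies between $\Cy_r$ and $\Cy_{2r}$. This gives a barrier $W$ for $f$ with $0\le W\le Cr^2\,\mathfrak Mf(z)$. Let $h$ solve $h_t-F(D^2h)=0$ in $\Cy_r$, with $h=u$ on $\partial_p\Cy_r$. As before, $|u-h|\le W$. Both $W$ and $u-h+W$ are $C^{2,1}$ solutions of $v_t-\Mm(D^2v)\ge0$ in $\Cy_r$. Applying (R5) to each of them,
\[
\fint_{\Cy_{r/2}}|D^2u-D^2h|^\varepsilon\le C\big(\mathfrak Mf(z)\big)^\varepsilon .
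\]
By (R3) applied to $h-L$, the maximum principle and \eqref{embed}, we also have $\osc_{\Cy_{\rho r}}D^2h\le C\rho^\gamma\,\mathfrak MG(z)$ for $\rho\le\frac12$. Since $r$ is arbitrary, these two bounds give
\[
\big(|D^2u|^\varepsilon\big)^\sharp\le C\rho^{-n-2}(\mathfrak Mf)^\varepsilon+C\rho^{\gamma\varepsilon}(\mathfrak MG)^\varepsilon .
\]
Take norms in $L^{p/\varepsilon,q/\varepsilon}$ and use $|u_t|\le|f|+C|D^2u|$. We find
\[
\|G\|_{p,q}\le C(\rho)\|f\|_{p,q}+C\rho^\gamma\|G\|_{p,q},
\]
and \eqref{CZ} follows by choosing $\rho$ small.

Now let $N/2<p<p_c(q)$, and let $u_j$, $j\ge4$, be as in Theorem \ref{thm:holder}(ii). Take $\eta\in C_c^\infty(\Cy_1)$ with $0\le\eta\le1$ and $\eta=1$ in $\Cy_{1/2}$. By (R2), $|Du_j|\le C$ on the support of $D\eta$. Hence $\partial_t(\eta u_j)-\Mp(D^2(\eta u_j))$ is bounded in $L^{p,q}$. If \eqref{CZ} held for $F=\Mp$, then $(\partial_t-\Delta)(\eta u_j)$ would be bounded in $L^{p,q}$ as well. Since $\kappa<2$, the heat kernel belongs locally to $L^{p',q'}$, where translations act continuously. The functions $\eta u_j$ would then be equicontinuous, contradicting $\osc_{\Cy_{1/j}}u_j=1$.
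\end{proof}

\end{document}
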